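# The differentiable Lawson–Simons sphere theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed submanifold $M^n$ of the unit sphere with $n\ge3$ and $|A|^2<2\sqrt{n-1}$ is diffeomorphic to the standard sphere. The codimension is arbitrary and the constant is sharp. For $n=3$ this proves a conjecture of Lawson and Simons, and for $n\ge7$ it excludes exotic spheres from their 1973 theorem. Under the same hypothesis, mean curvature flow converges to a round point or a great sphere, as conjectured by Liu, Xu, Ye and Zhao, for hypersurfaces with $n\ge3$ and in every codimension for $n\ge24$.

## 1. Introduction

Throughout, $M^n$ is a closed connected manifold immersed in the unit sphere $S^{n+q}$. Its second fundamental form is $A$, and $H=\operatorname{tr}A$. We say that *the flow converges* if the mean curvature flow of $M$ either shrinks to a round point in finite time or converges smoothly to a totally geodesic sphere.

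The product $S^1\times S^{n-1}\subset S^{n+1}$ with principal curvatures $(n-1)^{1/4}$ and $-(n-1)^{-1/4}$ has $|A|^2=2\sqrt{n-1}$. The question is whether everything below this value is a standard sphere.

### Previous results

Lawson and Simons [LS] proved that $M$ is *homeomorphic* to $S^n$ if $n\ge5$ and $|A|^2<2\sqrt{n-1}$. Shiohama and Xu [SX] extended this to orientable $M$ with $n\ge4$ and $|A|^2<\alpha(n,|H|)$, where
$$\alpha(n,|H|)=n+\frac{n}{2(n-1)}|H|^2-\frac{n-2}{2(n-1)}\sqrt{|H|^4+4(n-1)|H|^2}\ \ge\ 2\sqrt{n-1}.$$
Xu and Zhao [XZ] obtained a diffeomorphism under the same hypotheses for $n=4,5,6$.

For $n=3$ the Lawson–Simons argument requires $|A|^2<2$. The statement that $|A|^2<2\sqrt2$ forces $M\cong S^3$ is known as the Lawson–Simons conjecture, and is recorded as open in [LX1].

Huisken [Hu] (for $q=1$) and Baker [Ba] proved the following; see also Baker–Nguyen [BN].

> **(HB)** Let $n\ge4$, or $n=3$ and $q=1$. If $|A|^2<\frac1{n-1}|H|^2+2$, then the flow converges.

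Liu, Xu, Ye and Zhao [LXYZ] conjectured that if $|A|^2<2\sqrt{n-1}$, then the flow converges, and in particular $M$ is diffeomorphic to $S^n$; see [LX1, Conjecture 2]. To my knowledge, the best previous constants in arbitrary codimension are $\frac{3n+3}{2n+6}\sqrt{n-1}$ for $n\ge 6$ (Lei–Xu [LX1]) and $\sqrt{2n}$ (Pu [Pu]). For hypersurfaces, Lei and Xu [LX2] obtained a constant $k_n\ge\frac95\sqrt{n-1}$, which is the conjectured one when $n=10$. For minimal submanifolds, the sharp gap was recently found by Ge, Jia and Li [GJL].

### New results

**Theorem A.** *Let $n\ge3$ and $q\ge1$. If $|A|^2<2\sqrt{n-1}$, then $M$ is diffeomorphic to the standard $S^n$.*

The constant is sharp for every $n$. The statement fails for $n=2$, since the Veronese $\mathbb{RP}^2\subset S^4$ has $|A|^2=4/3$. The new cases, $n=3$ and $n\ge7$, come from the next two theorems.

**Theorem B.** *If $n=3$ and $|A|^2<\alpha(3,|H|)$, then $M$ is diffeomorphic to $S^3$.*

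This is sharp at every value of $|H|$, because products $S^1\times S^2$ attain equality.

**Theorem C.** *For each $n\ge5$ there is $t_n>0$ with the following property. If $|A|^2\le2\sqrt{n-1}$, then the mean curvature flow is smooth on $[0,t_n]$, and the induced metric at time $t_n$ has positive isotropic curvature.*

**Theorem D.** *Suppose that $n\ge24$ and $q$ is arbitrary, or that $n\ge3$ and $q=1$. If $|A|^2<2\sqrt{n-1}$, then the flow converges.*

To pass from Theorem C to Theorem A we use the simply connected case of the classification of manifolds with positive isotropic curvature.

> **(PIC)** A closed simply connected manifold of dimension $n\ge7$ with positive isotropic curvature is diffeomorphic to $S^n$.

This is due to Brendle [Br1] for $n\ge12$, to Chen [Che] for $n\ge9$, and to Brendle–Tsiamis [BT] in all dimensions; see also Cho [Cho] for $n=7,8$. Thus for $7\le n\le11$ Theorem A relies on recent preprints. Theorems B, C and D do not.

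We do not settle convergence of the flow when $3\le n\le23$ and $q\ge2$. Nor do we settle the differentiable theorem under the weaker hypothesis $|A|^2<\alpha(n,|H|)$ for general $n\ge7$.

### Method

The convergence results above rest on a fixed pinching condition preserved by the flow. We let the condition move. In the $(|H|^2,|A|^2)$-plane, the line $|A|^2=2\sqrt{n-1}$ is tangent to the conic $|A|^2=\alpha$. For hypersurfaces, the reaction terms of the flow act projectively on this plane and roll the line along the conic.

In higher codimension, normal curvature produces error terms. We absorb them by gradually lowering the weight of the components of $A$ that the conclusion does not need. Static pinching conditions depending on a frame appear in recent work of Chow [Chow].

The proof in dimension three is different. Perelman's entropy gives $|\pi_1(M)|\le2$, and a least-area projective plane excludes $\mathbb{RP}^3$.

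## 2. Moving pinching conditions

Let $M_t$, $0\le t<T$, be the maximal mean curvature flow. If $T<\infty$, then $|A|$ is unbounded [AB, Ba].

In orthonormal frames, $A$ is a family $(A_\alpha)$ of symmetric matrices. We use Frobenius norms, and double sums run over ordered pairs. Write
$$A_\alpha=X_\alpha+\frac{h_\alpha}{\sqrt n}I,\qquad \operatorname{tr}X_\alpha=0,\qquad y=|X|^2,\qquad w=|h|^2=\frac{|H|^2}{n},$$
so that $|A|^2=y+w$.

With $\Box=\nabla_t-\Delta$, the evolution equation [BN, §2] is
$$\Box A_\alpha=Q(A)_\alpha+2H_\alpha I-nA_\alpha,\qquad Q(A)_\alpha=\sum_\beta\big(\langle A_\alpha,A_\beta\rangle A_\beta+[A_\beta,[A_\beta,A_\alpha]]\big).$$
Setting $X_h=\sum h_\beta X_\beta$, we get
$$\Box X_\alpha=Q(X)_\alpha+h_\alpha X_h-nX_\alpha,\qquad \Box h_\alpha=\langle X_\alpha,X_h\rangle+(w+n)h_\alpha. \tag{2.1}$$
The inequality $|\nabla A|^2\ge\frac3{n+2}|\nabla H|^2$ of [AB] reads
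$$|\nabla X|^2\ge\tfrac{2(n-1)}{n+2}|\nabla h|^2. \tag{2.2}$$

### The moving line

Fix $0<b_0\le2\sqrt{n-1}$. Since $n\ge 3$, we have $b_0<n$. Put
$$b(t)=\frac{nb_0}{b_0+(n-b_0)e^{2nt}},\qquad a(t)=\frac{b\,(1-nb/b_0^2)}{n-b}.$$
Then $a(0)=-1$, $b(0)=b_0$, and
$$b'=2b(b-n),\qquad a'=2b(1+a)-4na. \tag{2.3}$$
The function $b$ decreases, and $a,b\to0$ as $t\to\infty$. We have $a<0$ as long as $b>b_0^2/n$. Finally,
$$1-(n-1)a=\frac{n}{n-b}\Big(1-b+\frac{(n-1)b^2}{b_0^2}\Big)\ge1-\frac{b_0^2}{4(n-1)},$$
so
$$a\le a_*:=\frac{b_0^2}{4(n-1)^2}. \tag{2.4}$$
The sharp constant enters here: $a_*<\frac1{n-1}$ exactly when $b_0<2\sqrt{n-1}$.

### The weighted norm

Fix a subspace $\mathfrak p$ of the traceless symmetric $n\times n$ matrices with $[\mathfrak p,[\mathfrak p,\mathfrak p]]\subset\mathfrak p$. Fix also a smooth function $\theta(t)\in(0,1]$.

Given an orthonormal tangent frame, split $X_\alpha=U_\alpha+Z_\alpha$ with $U_\alpha\in\mathfrak p$ and $Z_\alpha\perp\mathfrak p$. Define the following functions on the frame bundle:
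$$u=|U|^2,\qquad z=|Z|^2,\qquad \ell=u+\theta z,\qquad \Phi=\ell-aw-b,\qquad \mathcal E=\langle U+\theta Z,\,Q(X)\rangle .$$
Call a frame *maximal* if it maximizes $u$ among the frames at its base point. Since $\ell=\theta y+(1-\theta)u$, such a frame also maximizes $\Phi$.

Choose a unit normal $\nu$ with $h=|h|\nu$. Let $y_-$ and $\ell_-$ be the values of $y$ and $\ell$ on the part of $X$ orthogonal to $\nu$. Set
$$\mathcal R=\mathcal E-y\ell-w(\ell_--ay_-)+\big((1-\theta)b+\tfrac12\theta'\big)z .$$

**Lemma 2.1.** *Suppose $|A|^2\le b_0$ at $t=0$. Suppose that on $[0,t_1]\subset[0,T)$ we have $a\le\frac{2(n-1)}{n+2}\theta$, and that $\mathcal R\le2z\Phi$ at every maximal frame where $\Phi\ge0$. Then $\Phi\le0$ on $[0,t_1]$.*

*Proof.* Extend a frame at a point by parallel transport along radial geodesics and in time. At that point, (2.1) gives
$$\begin{aligned}\tfrac12\Box(\ell-aw)={}&-\mathcal G+\mathcal E-y\ell-w(\ell_--ay_-)+|A|^2(\ell-aw)\\&-n(\ell+aw)+\tfrac12(\theta'z-a'w),\end{aligned} \tag{2.5}$$
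where $\mathcal G=|\nabla U|^2+\theta|\nabla Z|^2-a|\nabla h|^2$. By (2.2), $\mathcal G\ge0$.

Substitute $\ell-aw=\Phi+b$. In the resulting term $b|A|^2$, use
$$|A|^2=\Phi+b+(1+a)w+(1-\theta)z .$$
By (2.3), the result is
$$\tfrac12\Box\Phi=-\mathcal G+\mathcal R+(|A|^2+b-n)\Phi .$$

Initially $\Phi\le|A|^2-b_0\le0$. Take $L>6\sup_{[0,t_1]}|A|^2$ and $\varepsilon>0$. If $\Phi$ reached $\varepsilon e^{Lt}$ for a first time, it would do so at a maximal frame. There $L\Phi\le\Box\Phi\le6|A|^2\Phi$, which is impossible. Let $\varepsilon\to0$. ∎

### Expansion of the reaction term

For families $P,P'$ of symmetric matrices, write
$$G(P)_{\alpha\beta}=\langle P_\alpha,P_\beta\rangle,\qquad \Omega(P)_{\alpha\beta}=[P_\alpha,P_\beta],\qquad \Omega(P,P')_{\alpha\beta}=[P_\alpha,P'_\beta]+[P'_\alpha,P_\beta].$$
Commutation with a symmetric matrix is self-adjoint. Hence
$$\mathcal E=\langle G(U)+\theta G(Z),\,G(X)\rangle+\big\langle\Omega(U)+\tfrac{1+\theta}2\Omega(U,Z)+\theta\Omega(Z),\ \Omega(X)\big\rangle .$$
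Here $G(X)=G(U)+G(Z)$ and $\Omega(X)=\Omega(U)+\Omega(U,Z)+\Omega(Z)$. The hypothesis on $\mathfrak p$ gives $\langle\Omega(U),\Omega(U,Z)\rangle=0$. Therefore
$$\mathcal E=q_0+(1+\theta)q_2+(1+3\theta)q_3+\theta q_4, \tag{2.6}$$
where
$$\begin{aligned}q_0&=|G(U)|^2+|\Omega(U)|^2, & q_2&=\langle G(U),G(Z)\rangle+\tfrac12|\Omega(U,Z)|^2+\langle\Omega(U),\Omega(Z)\rangle,\\ q_3&=\tfrac12\langle\Omega(U,Z),\Omega(Z)\rangle, & q_4&=|G(Z)|^2+|\Omega(Z)|^2 .\end{aligned}$$
The Li–Li inequality [LL], valid for any family of symmetric matrices, states that
$$q_4\le\tfrac32z^2. \tag{2.7}$$
At a maximal frame, differentiating $u$ under rotations of the frame gives
$$\sum_\alpha[U_\alpha,Z_\alpha]=0. \tag{2.8}$$

## 3. Positive isotropic curvature: proof of Theorem C

Identify $e_1,\dots,e_4$ with the quaternions $1,i,j,k$. Let $L_1,L_2,L_3$ be left multiplication by $i,j,k$. Let $\rho_1,\rho_2,\rho_3$ be right multiplication by the elements of an orthonormal basis of the imaginary quaternions.

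These six skew matrices are mutually orthogonal and have norm $2$. The nine products $L_i\rho_\alpha$ also have norm $2$, and form an orthogonal basis of the traceless symmetric $4\times4$ matrices. They satisfy
$$[L_i\rho_\alpha,L_j\rho_\beta]=-\delta_{ij}[\rho_\alpha,\rho_\beta]-\delta_{\alpha\beta}[L_i,L_j]. \tag{3.1}$$

Put $\sigma_\alpha=L_1\rho_\alpha$, so that $\sigma_\alpha\sigma_\beta+\sigma_\beta\sigma_\alpha=2\delta_{\alpha\beta}I_4$. In this section
$$\mathfrak p=\operatorname{span}(\sigma_1,\sigma_2,\sigma_3),$$
extended by zero to $\mathbb R^n$. This is the space of traceless symmetric $4\times4$ matrices commuting with $L_1$, so $[\mathfrak p,[\mathfrak p,\mathfrak p]]\subset\mathfrak p$.

Writing $A_{ij}=A(e_i,e_j)$, we have
$$u=\tfrac14|A_{11}+A_{22}-A_{33}-A_{44}|^2+|A_{13}+A_{24}|^2+|A_{14}-A_{23}|^2 .$$
By the Gauss equation, the isotropic curvature of the frame is
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}=4-u+\tfrac14|A_{11}+A_{22}+A_{33}+A_{44}|^2. \tag{3.2}$$
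So it suffices to reach $u<4$ in all frames.

**Lemma 3.1.** *If $\frac16\le\theta\le1$, then $\mathcal E\le\ell^2+2\ell z$ at every maximal frame.*

*Proof.* Adding zero matrices, we may assume $q\ge3$. By the singular value decomposition, we can choose the normal frame and the $\rho_\alpha$ so that
$$U_\alpha=\tfrac12s_\alpha\sigma_\alpha,\qquad s_\alpha\ge0,\qquad u=\sum s_\alpha^2 .$$
Here $s_\alpha$, $\rho_\alpha$ and $\sigma_\alpha$ are zero for $\alpha>3$. Then
$$q_0=\sum s_\alpha^4+\sum_{\alpha\ne\beta}s_\alpha^2s_\beta^2=u^2 .$$

With respect to $\mathbb R^4\oplus\mathbb R^{n-4}$, split $Z=Y+D+B$ orthogonally:
$$Y_\alpha=\frac12\sum_{i=2,3}\sum_\beta\zeta^i_{\alpha\beta}L_i\rho_\beta,\qquad D_\alpha=\begin{pmatrix}\tau_\alpha I_4&0\\0&D'_\alpha\end{pmatrix},\qquad B_\alpha=\begin{pmatrix}0&V_\alpha\\V_\alpha^T&0\end{pmatrix}.$$
We set $\zeta^i_{\alpha\beta}=0$ for $\beta>3$, so $|Y|^2=\sum(\zeta^i_{\alpha\beta})^2$.

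We have $\Omega(U,D)=0$. The family $\Omega(U,Y)$ lies in the upper left block, and $\Omega(U,B)$ lies in the off-diagonal blocks. The upper left block of $\Omega(Z)_{\alpha\beta}$ is
$$[Y_\alpha,Y_\beta]+V_\alpha V_\beta^T-V_\beta V_\alpha^T,$$
and its off-diagonal part is $\Omega(Y+D,B)_{\alpha\beta}$. Consequently $q_2$, viewed as a quadratic form in $Z$, splits as $q_2(Y)+q_2(D)+q_2(B)$.

*The $D$ term.* We have $q_2(D)=\sum s_\alpha^2|D_\alpha|^2\le u|D|^2$.

*The $Y$ term.* By (3.1),
$$\Omega(U,Y)_{\alpha\beta}=-\tfrac14\sum_{i=2,3}\big(s_\alpha\zeta^i_{\beta\alpha}-s_\beta\zeta^i_{\alpha\beta}\big)[L_1,L_i], \tag{3.3}$$
and
$$\langle\Omega(U),\Omega(Y)\rangle=\sum_{i,\alpha,\beta}s_\alpha s_\beta\big(\zeta^i_{\alpha\alpha}\zeta^i_{\beta\beta}-\zeta^i_{\alpha\beta}\zeta^i_{\beta\alpha}\big).$$
It follows that
$$q_2(Y)=\sum_i\Big[\Big(\sum_\alpha s_\alpha\zeta^i_{\alpha\alpha}\Big)^2+\sum_{\alpha\ne\beta}\Big((s_\alpha^2+s_\beta^2)(\zeta^i_{\alpha\beta})^2-2s_\alpha s_\beta\zeta^i_{\alpha\beta}\zeta^i_{\beta\alpha}\Big)\Big].$$
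Since $s_\alpha^2+s_\beta^2\le u$ for $\alpha\ne\beta$, Cauchy–Schwarz gives
$$q_2(Y)\le2u|Y|^2,\qquad|\Omega(U,Y)|^2\le2u|Y|^2. \tag{3.4}$$

*The $B$ term.* The off-diagonal block of (2.8) says that $\sum s_\alpha\sigma_\alpha V_\alpha=0$. Put $m=\sum s_\alpha^2|V_\alpha|^2$, so that $\langle G(U),G(B)\rangle=2m$. The anticommutation relations give
$$\langle\Omega(U),\Omega(B)\rangle=\sum_{\alpha\ne\beta}s_\alpha s_\beta\langle\sigma_\alpha V_\alpha,\sigma_\beta V_\beta\rangle=-m$$
and
$$\tfrac12|\Omega(U,B)|^2=\tfrac14\sum_{\alpha,\beta}|s_\alpha\sigma_\alpha V_\beta-s_\beta\sigma_\beta V_\alpha|^2=\tfrac14u|B|^2-m .$$
Thus
$$q_2(B)=\tfrac14u|B|^2,\qquad|\Omega(U,B)|^2\le\tfrac12u|B|^2. \tag{3.5}$$

*The cubic term.* By (3.3), each $\Omega(U,Y)_{\alpha\beta}$ lies in $\operatorname{span}(L_2,L_3)$. Its operator norm is therefore half its norm, and by (3.1) it is orthogonal to $[Y_\alpha,Y_\beta]$. Hence, by (3.4),
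$$\tfrac12\langle\Omega(U,Y),\Omega(Z)\rangle=\sum_{\alpha,\beta}\langle\Omega(U,Y)_{\alpha\beta}V_\beta,V_\alpha\rangle\le\tfrac14|\Omega(U,Y)||B|^2\le\tfrac{\sqrt2}4\sqrt u\,|Y||B|^2 .$$

The matrix $Y_\alpha$ anticommutes with $L_1$, so its spectrum is symmetric and $\|Y_\alpha\|_{\rm op}\le|Y_\alpha|/\sqrt2$. Also $|\tau_\alpha|+|D'_\alpha|\le\frac{\sqrt5}2|D_\alpha|$. The upper right block of $[Y_\alpha+D_\alpha,B_\beta]$ is $(Y_\alpha+\tau_\alpha)V_\beta-V_\beta D_\alpha'$. It follows that
$$|\Omega(Y+D,B)|\le\big(\sqrt2|Y|+\sqrt5|D|\big)|B| .$$
By (3.5),
$$\tfrac12\langle\Omega(U,B),\Omega(Z)\rangle\le\sqrt u\,\big(\tfrac12|Y|+\sqrt{5/8}\,|D|\big)|B|^2 .$$

*Conclusion.* Put $p=|Y|^2+|D|^2$ and $r=|B|^2$, so $z=p+r$. Since $(\frac12+\frac{\sqrt2}4)^2+\frac58=1+\frac{\sqrt2}4<\frac75$, we have shown that
$$q_2\le2uz-\tfrac74ur,\qquad q_3\le r\sqrt{\tfrac75up}.$$
Using (2.6), (2.7) and $z^2\ge4pr$, we obtain
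$$\ell^2+2\ell z-\mathcal E\ \ge\ r\Big[\tfrac74(1+\theta)u+2\theta(1+2\theta)p-(1+3\theta)\sqrt{\tfrac75up}\Big].$$
The bracket is nonnegative if $(1+3\theta)^2\le10\theta(1+\theta)(1+2\theta)$. This is the inequality $20\theta^3+21\theta^2+4\theta\ge1$, which holds for $\theta\ge\frac16$. ∎

**Proof of Theorem C.** Take $b_0=2\sqrt{n-1}\ge4$ and
$$\theta=1-2\log\frac{n-b}{n-b_0},\qquad\text{so that}\qquad\theta'=-4b .$$
The inequality $(\sqrt{n-1}-3)^2\ge0$ is equivalent to $\frac{n-4}{n-b_0}\le\frac32$. Hence, as long as $b\ge4$,
$$\theta\ge1-2\log\tfrac32>\tfrac16 .$$
In this range we also have $a<0$, because $b_0^2/n<4$. So there is $t_n>0$ with $b(t_n)<4$ such that $\theta\ge\frac16$ and $a<0$ on $[0,t_n]$.

On this interval $\ell\le b+\Phi$ and $\ell_--ay_-\ge0$. At a maximal frame, Lemma 3.1 and $y=\ell+(1-\theta)z$ give $\mathcal E-y\ell\le(1+\theta)\ell z$. Therefore
$$\mathcal R\le(1+\theta)(b+\Phi)z+\big((1-\theta)b-2b\big)z=(1+\theta)z\Phi .$$
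By Lemma 2.1, $u+\theta z+|a|w\le b$ in every frame for $t\in[0,t_n]\cap[0,T)$. This bounds $|A|$, so $T>t_n$. At time $t_n$ we have $u\le b(t_n)<4$, and (3.2) finishes the proof. ∎

## 4. Convergence of the flow: proof of Theorem D

In this section
$$\mathfrak p=\mathbb RE,\qquad E=\sqrt{\tfrac n{n-1}}\,\big(e_1e_1^T-\tfrac1nI\big),$$
so $|E|=1$ and $u=\frac n{n-1}|X(e_1,e_1)|^2$.

**Lemma 4.1.** *If $n\ge17$ and $\frac14\le\theta\le1$, then $\mathcal E-y\ell\le\frac98\ell z$ at every maximal frame.*

*Proof.* We may assume $u>0$, since otherwise $X=0$. Choose the normal frame so that $U_1=\sqrt u\,E$ and $U_\alpha=0$ for $\alpha>1$. Then $q_0=u^2$.

Write $Z=B+D$, where $D_\alpha$ is supported on $e_1^\perp$ and $B_\alpha$ consists of the entries $(1,j)$ and $(j,1)$ with $j>1$. We have $[E,D_\alpha]=0$ and $|[E,B_\alpha]|^2=\frac n{n-1}|B_\alpha|^2$. So (2.8) gives $B_1=0$, and
$$q_2=u|D_1|^2+\tfrac n{n-1}u|B|^2\le\tfrac n{n-1}uz .$$
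Since $D_1$ is traceless, $\|D_1\|_{\rm op}^2\le\frac{n-1}n|D_1|^2$. Hence
$$q_3=\sqrt u\sum_\beta\langle[E,B_\beta],[D_1,B_\beta]\rangle\le\sqrt u\,|D_1||B|^2\le\tfrac2{3\sqrt3}\sqrt u\,z^{3/2}.$$
Now use (2.6), (2.7) and $1+3\theta\le4\sqrt\theta$:
$$\mathcal E-y\ell\le z\Big[\tfrac2{n-1}u+\tfrac8{3\sqrt3}\sqrt{u\theta z}+\tfrac12\theta z\Big]\le z\Big[\big(1+\tfrac2{n-1}\big)u+\big(\tfrac{16}{27}+\tfrac12\big)\theta z\Big]\le\tfrac98\ell z. \qquad∎$$

**Lemma 4.2.** *Let $\kappa=(1+\theta)/\sqrt\theta$. In every frame,*
$$\mathcal E-y\ell\le(\kappa-1)(y\ell_-+y_-\ell).$$

*Proof.* Put $P=U+\theta Z$, $y_\alpha=|X_\alpha|^2$ and $\ell_\alpha=\langle P_\alpha,X_\alpha\rangle$. Then
$$2\sqrt\theta\,|P_\alpha||X_\alpha|\le|P_\alpha|^2+\theta|X_\alpha|^2=(1+\theta)\ell_\alpha .$$
Symmetric matrices satisfy $|[S,S']|\le\sqrt2|S||S'|$. So in every normal frame
$$K:=\sum_{\alpha,\beta}\langle[X_\beta,P_\alpha],[X_\beta,X_\alpha]\rangle\le\kappa\sum_{\alpha\ne\beta}\ell_\alpha y_\beta, \tag{4.1}$$
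and $K$ does not depend on the normal frame.

In a normal frame that diagonalizes $G(X)$,
$$\mathcal E-y\ell=K-\sum_{\alpha\ne\beta}\ell_\alpha y_\beta\le(1-\kappa^{-1})K .$$
Now apply (4.1) in a normal frame whose first vector is $\nu$. ∎

**Proof of Theorem D.** Choose $b_0$ with $\max_{M_0}|A|^2<b_0<2\sqrt{n-1}$. Then $a_*<\frac1{n-1}$. By (HB), it suffices to find one time at which $y<\frac w{n-1}+2$ everywhere.

*Step 1: pinching.* If $q=1$, take $\theta\equiv1$. Then $\mathcal R=0$, and $a<\frac12<\frac{2(n-1)}{n+2}$.

If $q\ge2$ and $n\ge24$, take
$$\theta=1-\frac98\cdot\frac{b_0-b}{n-b_0},\qquad\text{so that}\qquad(1-\theta)b+\tfrac12\theta'=-\tfrac98b .$$
Since $n^2\ge25(n-1)$, we have $b_0\le\frac25n$, and hence $\theta\ge\frac14$. Thus $y\le4\ell$, $y_-\le4\ell_-$ and $\kappa\le\frac52$. Also $a\le\frac1{16}$, so $\ell\le b+\Phi+\frac w{16}$.

At a maximal frame with $\Phi\ge0$, Lemmas 4.1 and 4.2 give
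$$\mathcal E-y\ell\le\ell\min\{\tfrac98z,\,12\ell_-\}\le\tfrac98(b+\Phi)z+\tfrac34w\ell_- .$$
Since $\ell_--ay_-\ge\frac34\ell_-$, we get $\mathcal R\le\frac98z\Phi$.

In both cases Lemma 2.1 gives, in all frames and for all $t<T$,
$$u+\theta z\le aw+b\le a_*w+b_0 . \tag{4.2}$$
If $T=\infty$ we are done, because $y\le4(aw+b)$ and $a,b\to0$.

So assume $T<\infty$. By (4.2), $w$ is unbounded. The remaining steps adapt the derivative estimates of [HS] and the blow-up argument of [BN].

*Step 2: derivative estimates.* By (4.2), $y\le\frac12w+4b_0$. So the function
$$f=\tfrac34w-y+4b_0+1$$
is comparable to $1+w$ and to $1+|A|^2$. Since $\frac34<\frac{2(n-1)}{n+2}$, (2.1) and (2.2) give $\Box f\ge\varepsilon|\nabla A|^2-Cf^2$ for some $\varepsilon\in(0,1)$. We claim that
$$|\nabla^kA|^2\le C_kf^{k+1}\qquad\text{for all }k\ge0. \tag{4.3}$$

Assume this for orders less than $k$, where $k\ge1$. Differentiating the evolution equation gives
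$$|\Box\nabla^kA|\le Cf|\nabla^kA|+Cf^{(k+3)/2}.$$
Let $\phi=f$ if $k=1$. If $k\ge2$, let $\phi=Nf^k-|\nabla^{k-1}A|^2$ with $N$ large. Then $\phi$ is comparable to $f^k$, and $\Box\phi\ge\varepsilon|\nabla^kA|^2-Cf^{k+1}$.

Put $\chi=|\nabla^kA|^2/\phi$. Convexity of $(v,\phi)\mapsto|v|^2/\phi$ gives
$$\Box\chi\le\frac{2\langle\nabla^kA,\Box\nabla^kA\rangle}{\phi}-\frac\chi\phi\,\Box\phi\le Cf^2-\tfrac\varepsilon2\chi^2 .$$
At a new maximum of $\chi/f$ we therefore have
$$0\le\Box\chi-\frac\chi f\,\Box f\le Cf^2+Cf\chi-\tfrac\varepsilon2\chi^2 .$$
So $\chi/f$ is bounded, which proves (4.3). In particular $|\nabla f|\le Cf^{3/2}$ and $|\partial_tf|\le Cf^2$.

*Step 3: points of high curvature are almost umbilic.* Let
$$c=\lim_{\Lambda\to\infty}\ \sup_{\{w\ge\Lambda\}}\frac yw .$$
By (4.2), $c<\frac12$ if $q=1$, and $c<\frac13$ if $q\ge2$. Suppose $c>0$.

Take space-time points with $w\to\infty$ and $y/w\to c$, and rescale parabolically so that $w=1$ at these points. By Step 2, a subsequence converges smoothly, on a backward parabolic neighborhood of fixed size, to a flow in $\mathbb R^{n+q}$ with $w>0$. The limit satisfies $u\le a_*w$ in every frame. It also satisfies $\Psi:=y-cw\le0$, with equality at the base point.

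In Euclidean space, (2.5) holds without the term $-n(\ell+aw)$. Apply it with $\theta=1$ and $a=c$. Lemma 4.2 gives $\mathcal E-y^2\le2yy_-\le2cwy_-$. Hence, for some $\varepsilon'>0$,
$$\tfrac12\Box\Psi\le-\varepsilon'|\nabla A|^2-(1-3c)wy_-+|A|^2\Psi\le0 .$$
Here $y_-=0$ if $q=1$. The strong maximum principle gives $\Psi\equiv0$. Therefore $\nabla A\equiv0$ and $y_-\equiv0$.

Thus $A$ takes values in the parallel line spanned by $H$. The Ricci identity and the Gauss equation show that its principal curvatures satisfy $\lambda_i\lambda_j(\lambda_i-\lambda_j)=0$. They are not all equal, since $c>0$, so one of them vanishes. If $A(e_1,e_1)=0$, then $u=\frac w{n-1}>a_*w$, a contradiction. Hence $c=0$.

*Step 4: conclusion.* By Step 3 and (4.2), $y\le\eta w+C_\eta$ for every $\eta>0$. Choose $(p_j,t_j)$ with
$$|A|(p_j,t_j)=\max_{M\times[0,t_j]}|A|\to\infty,$$
and rescale so that this maximum is $1$.

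By (4.3), a subsequence of the pointed submanifolds $(M_{t_j},p_j)$ converges smoothly to a complete submanifold of $\mathbb R^{n+q}$. The limit is totally umbilic and not flat, so it is a round sphere. Since the limit is compact and $M$ is connected, the convergence is global. So $y<\frac w{n-1}$ on $M_{t_j}$ for large $j$, and (HB) applies. ∎

**Remark.** One can start the argument at any time on the trajectory of $(a,b,\theta)$. Theorem D therefore also holds under each of the conditions
$$|A|^2<\beta+\frac{4(n-1)-\beta^2}{4(n-1)(n-\beta)}\,|H|^2,\qquad 2\le\beta\le2\sqrt{n-1}.$$
These interpolate between the Huisken–Baker condition and the Lawson–Simons condition.

## 5. Dimension three: proof of Theorem B

Let $n=3$, and let $R=6+|H|^2-|A|^2$ be the scalar curvature. Since $\alpha(3,|H|)\le3+\frac12|H|^2$, the hypothesis gives
$$R>3+\tfrac12|H|^2. \tag{5.1}$$
Solving a quadratic equation shows that the hypothesis is equivalent to
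$$|X|^2+\tfrac1{\sqrt6}|H||X|<3+\tfrac13|H|^2 .$$

In any orthonormal frame, $|A_{11}+A_{22}|=|\frac23H-X_{33}|\le\frac23|H|+\sqrt{2/3}\,|X|$. Hence
$$R-2-\tfrac12|A_{11}+A_{22}|^2\ \ge\ \tfrac43\Big(3+\tfrac13|H|^2-|X|^2-\tfrac1{\sqrt6}|H||X|\Big)>0. \tag{5.2}$$

The Gauss equation gives $R_{1212}\le1+\frac14|A_{11}+A_{22}|^2$. So (5.2) implies $2\operatorname{Ric}_{33}=R-2R_{1212}>0$. By Hamilton's theorem [Ha], the normalized Ricci flow of the induced metric $g_0$ converges to a round metric, and $M\cong S^3/\Gamma$. We must show that $\Gamma$ is trivial.

### An entropy inequality

Brendle [Br2] proved the following. If $\Sigma^d$ is a closed submanifold of a Euclidean space, $\phi>0$ is smooth and $\int\phi^2=1$, then
$$\int\phi^2\log\phi^2+d+\tfrac d2\log4\pi\ \le\ \mathcal I:=\int\big(4|\nabla\phi|^2+|H_\Sigma|^2\phi^2\big).$$
By approximation, this holds for all smooth $\phi$ with $\int\phi^2=1$. It also holds for immersions: add a small multiple of an embedding in extra coordinates and pass to the limit. For $d=4$, optimizing over dilations gives
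$$\int\phi^2\log\phi^2\le2\log\frac{\mathcal I}{8\pi e}. \tag{5.3}$$

**Lemma 5.1.** *Let $F:M^3\to S^{3+q}$ be any closed immersion. Let $\varphi$ be smooth with $\int_M\varphi^2=1$, and put $\mathcal J=\int_M(4|\nabla\varphi|^2+|H|^2\varphi^2)$. Then*
$$\int_M\varphi^2\log\varphi^2\le\tfrac32\log\Big(1+\frac{\mathcal J}6\Big)-\log(2\pi^2).$$

*Proof.* The cone $(r,x)\mapsto rF(x)$ has metric $dr^2+r^2g$ and mean curvature $H/r$.

Each piece $r_1\le r\le r_2$ of the cone, with $r_1>0$, is part of a closed immersed manifold. Indeed, take $(x,\tau)\mapsto(r(\tau)F(x),\xi(\tau))$, where $(r,\xi)$ is a closed curve in the half-plane $r>0$ containing the segment $[r_1,r_2]\times\{0\}$. So (5.3) holds for compactly supported functions on the cone.

Cutting off near $r=0$ and $r=\infty$, we see that (5.3) also holds for $\phi=v(r)\varphi(x)$, where
$$v^2=\frac{s^ke^{-s}}{8\,\Gamma(k+2)},\qquad s=\frac{r^2}4,\qquad k=\frac{\mathcal J}{12}.$$
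In this proof $\Gamma(\cdot)$ is Euler's function, and $\psi=(\log\Gamma)'$.

The measure $v^2r^3\,dr=s^{k+1}e^{-s}ds/\Gamma(k+2)$ is a probability measure. With respect to it, the means of $s$, $1/s$ and $\log s$ are $k+2$, $\frac1{k+1}$ and $\psi(k+2)$. Since $4v'^2/v^2=k^2/s-2k+s$, we find
$$\mathcal I=\frac{k^2+\mathcal J/4}{k+1}+2-k=\frac{4k+2}{k+1}$$
and
$$\int v^2\log v^2\;r^3dr=k\psi(k+2)-(k+2)-\log\big(8\Gamma(k+2)\big).$$
Thus (5.3) becomes
$$\int_M\varphi^2\log\varphi^2+\log(2\pi^2)\le2\log\frac{2k+1}{k+1}+\gamma(k), \tag{5.4}$$
where $\gamma(k)=k-k\psi(k+2)+\log\Gamma(k+2)$.

The standard bound $\psi'(x)\ge\frac1x+\frac1{2x^2}$ gives
$$\psi'(k+2)\ge\frac{2k+5}{2(k+2)^2}\ge\frac{2k}{(k+1)(2k+1)} .$$
Hence
$$\gamma'(k)=1-k\psi'(k+2)\le\frac2{k+1}-\frac1{2k+1}.$$
Since $\gamma(0)=0$, we get $\gamma(k)\le2\log(k+1)-\frac12\log(2k+1)$. So the right side of (5.4) is at most $\frac32\log(1+2k)$. ∎

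### The fundamental group has order at most two

For a metric $g$ on $M$ with $R>0$, put
$$\mathcal F(\varphi)=\int\big(4|\nabla\varphi|^2+R\varphi^2\big),\qquad \bar\nu(g)=\inf_{\int\varphi^2=1}\Big(\tfrac32\log\mathcal F(\varphi)-\int\varphi^2\log\varphi^2\Big).$$
Perelman's entropy is
$$\mu(g,\tau)=\inf_{\int\varphi^2=1}\Big(\tau\mathcal F(\varphi)-\int\varphi^2\log\varphi^2\Big)-\tfrac32\log(4\pi\tau)-3 .$$
Minimizing over $\tau$ shows that $\bar\nu(g)$ and $\inf_{\tau>0}\mu(g,\tau)$ differ by a universal constant. Along the Ricci flow, $\mu(g_0,\tau+t)\le\mu(g_t,\tau)$ by [Pe, §3]. Hence $\bar\nu(g_0)\le\bar\nu(g_t)$. We compare the two ends of the flow, in the spirit of [CHI].

For $g_0$, (5.1) gives $\mathcal F\ge3(1+\mathcal J/6)$. By Lemma 5.1,
$$\bar\nu(g_0)\ge\log\big(3^{3/2}\cdot2\pi^2\big).$$
Let $\bar R_t$ be the average scalar curvature of $g_t$. Testing with constant functions and using Hamilton's theorem, we get
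$$\bar\nu(g_t)\le\log\big(\bar R_t^{3/2}\operatorname{Vol}(g_t)\big)\longrightarrow\log\big(6^{3/2}\cdot2\pi^2/|\Gamma|\big)$$
as $t$ tends to the singular time. Therefore $|\Gamma|\le2^{3/2}<3$.

### Excluding projective space

Suppose $|\Gamma|=2$, so that $M\cong\mathbb{RP}^3$. We use two known results.

- Bray, Brendle, Eichmair and Neves [BBEN, Propositions 5–7]: if a closed three-manifold contains an embedded projective plane, then it contains one of least area, $\Sigma$, and $\int_\Sigma R\le12\pi$.
- Li and Yau [LY]: every immersed projective plane in a Euclidean space satisfies $\frac14\int|H_\Sigma|^2\ge6\pi$.

The surface $\Sigma$ is minimal in $M$. If $e_1,e_2$ span its tangent plane, its mean curvature in $\mathbb R^{4+q}$ therefore satisfies $|H_\Sigma|^2=4+|A_{11}+A_{22}|^2$. By (5.2),
$$12\pi\ \ge\ \int_\Sigma R\ >\ \frac12\int_\Sigma|H_\Sigma|^2\ \ge\ 12\pi ,$$
a contradiction. This proves Theorem B. ∎

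## 6. Proof of Theorem A

For $n=3$, apply Theorem B and $\alpha(3,|H|)\ge2\sqrt2$.

Let $n\ge5$. We recall the Lawson–Simons argument that $M$ is simply connected. If it is not, take a shortest noncontractible closed geodesic, with unit tangent $e_1$. Project the vectors of an orthonormal basis of $\mathbb R^{n+q+1}$ onto $e_1^\perp\subset TM$. The second variations of length along these fields sum to
$$\int\Big(\sum_{j\ge2}\big(2|A_{1j}|^2-\langle A_{11},A_{jj}\rangle\big)-(n-1)\Big)\le\int\Big(\tfrac{\sqrt{n-1}}2|A|^2-(n-1)\Big)<0,$$
a contradiction.

For $n\ge7$, Theorem C gives a metric of positive isotropic curvature on $M$, and (PIC) shows that $M$ is diffeomorphic to $S^n$. For $n\ge24$, Theorem D gives a second proof that does not use Ricci flow.

For $n=4,5,6$, the result is that of [XZ] once $M$ is known to be orientable. This remains to be checked only for $n=4$. Suppose $M^4$ is not orientable. Its orientation cover is $S^4$ by [XZ], so $\chi(M)=1$ and $\pi_1(M)=\mathbb Z_2$. Poincaré duality then gives $H_2(M;\mathbb Z_2)\ne0$.

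On the other hand, by [LS] this group vanishes if
$$\sum_{i\le2<j}\big(2|A_{ij}|^2-\langle A_{ii},A_{jj}\rangle\big)<4$$
in every orthonormal frame. The left side is at most $|A|^2<2\sqrt3<4$, a contradiction. ∎
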